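\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\B}{\mathsf B}
\newcommand{\OO}{\mathsf O}
\newcommand{\IP}{\mathbb P}
\newcommand{\IE}{\mathbb E}
\newcommand{\IQ}{\mathbb Q}
\newcommand{\M}{\mathbf M}
\newcommand{\J}{\mathbf J}
\newcommand{\n}{\mathbf n}
\newcommand{\one}{\mathbf 1}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\EE}{\mathcal E}
\newcommand{\RR}{\mathcal R}
\newcommand{\BRI}{\operatorname{BRI}}
\newcommand{\inr}{\operatorname{inr}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\lcap}{\operatorname{lcap}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{df}[theo]{Definition}
\newtheorem{prop}[theo]{Proposition}
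\newtheorem{cor}[theo]{Corollary}

\title{On the size and the shape of the largest holes\\ of Brownian motion on the two-dimensional torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe the largest connected components of the complement of a Brownian path run for a long time $t$ on the two-dimensional torus. At the scale $t^{-1/8}e^{-\sqrt{\pi t/2}}$ they gather in a mixed Poisson number of clusters, which converge in total variation to independent copies of a self-similar random open set. This set is obtained by conditioning the critical two-dimensional Brownian random interlacement. As a consequence, the largest area, the largest diameter and the principal Dirichlet eigenvalue have limit laws, and the largest component has a limiting shape.
\end{abstract}

\section{Introduction}

A Brownian path on the two-dimensional torus cuts the torus into infinitely many connected components, which we call \emph{holes}. This paper is about the size, the number and the shape of the largest holes that remain after a long time.

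Two-dimensional random interlacements were introduced in~\cite{CPV16}, and their Brownian version in~\cite{CP20}, to describe the trajectory near a point which is conditioned to be still uncovered. Their intensity $\alpha$ is the elapsed fraction of the cover time, and $\alpha=1$ is critical. Collin and Popov~\cite{CoP25} studied the connected components of the vacant set of this model. They showed that in several regimes the component of a given point is bounded by a single trajectory, and is close to the \emph{Brownian amoeba}, the shape found by Werner~\cite{Wer94} for the small holes of a planar Brownian path. The largest holes of the torus, however, do not sit at given points: their locations are selected by the trajectory. For random walk in a planar domain, Abe and Biskup~\cite{AB22} found interlacements around a typical uncovered vertex, at times which are a fraction less than one of the cover time.

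The geometry of the largest vacant regions of the torus was studied by Goodman and den Hollander~\cite{GH14}. They determined the extremal volume, capacity and Dirichlet eigenvalue in dimensions $d\geq3$, and left the planar case open. In two dimensions, the quantity that is well understood is the radius of the largest vacant disk, or equivalently the cover time. Its leading order was found in~\cite{DPRZ04}, the second order in~\cite{BK17}, and tightness (on the sphere) in~\cite{BRZ20}. Recently Dembo, Rosen and Zeitouni~\cite{DRZ26} obtained its limit law; see \cite{LS26,Zho26} for random walks. The principal eigenvalue is comparable to the inverse square of this radius, and the expected torsional rigidity is known up to constants~\cite{BBH18}. These results say little about the holes themselves, since a hole may have a large area or diameter without containing a large disk.

We prove that the whole family of large holes converges, in total variation (Theorem~\ref{t_main}). This gives limit laws for the largest area, the largest diameter and the bottom of the Dirichlet spectrum, and a limiting shape for the largest hole (Corollary~\ref{c_size}). The limit is built from the critical Brownian interlacement, conditioned to have a leftmost large component, and the boundaries of its components are absolutely continuous with respect to the $\mathrm{SLE}_{8/3}$ loop measure (Theorem~\ref{t_BRI}).

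The theorem of~\cite{DRZ26} is an input of the proof. We use only its statement, and transfer it from disks to holes by resampling the trajectory around one cluster of holes at a time. The cluster law is constructed by a concentric decomposition and entropic repulsion, following the strategy of Biskup and Louidor~\cite{BL18} for the Gaussian free field. The use of a zero-dimensional Bessel process above a barrier comes from \cite{BK17,BRZ20}, and the decoupling of excursions across wide annuli goes back to~\cite{DPRZ04}.

\section{Formal definitions and results}

We write $\B(x,r)$ for the open disk with center $x$ and radius $r$, and $\B(r)=\B(0,r)$. For an open set~$A$, let $\inr(A)$ be the supremum of the radii of the disks contained in $A$, and let
\[
 A^{\lambda}=\text{the union of the connected components of $A$ with diameter greater than }\lambda .
\]
Open sets carry the $\sigma$-field generated by the events $\{F\subset A\}$, $F$ compact.

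Let $W$ be a standard Brownian motion on $\T=\C/\Z^2$, started at a uniform point. The holes at time $t$ are the connected components of $\T\setminus W[0,t]$. By continuity of $W$, only finitely many of them have diameter above a given positive number. Put
\[
 \eps_t=t^{-1/8}\exp\big(-\sqrt{\pi t/2}\,\big).
\]
Let $\mathcal C_\eps$ be the time $W$ needs to come within distance $\eps$ of every point. Theorem~1.1 of~\cite{DRZ26} states that, for a positive and finite random variable $X_\star$ and all real $z$,
\[
 \lim_{\eps\to0}\IP\big[\sqrt{2\pi\mathcal C_\eps}\leq 2\ln\eps^{-1}-\tfrac12\ln\ln\eps^{-1}+z\big]=\IE\exp(-X_\star e^{-2z}).
\]
With $Z=\sqrt{2/\pi}\,X_\star$, this reads
\begin{equation}\label{DRZ}
 \lim_{t\to\infty}\IP\big[\inr(\T\setminus W[0,t])\leq u\eps_t\big]=\IE\exp(-Zu^{-4}),\qquad u>0.
\end{equation}

\begin{df}
A \emph{cluster} is a nonempty bounded open subset of $\C$, considered up to translations. Fix $a>0$, consider the holes with diameter greater than $a\eps_t$, and link two of them if their distance is at most $\sqrt{\eps_t}$. Let $n_t(a)$ be the number of resulting connected classes. The \emph{$a$-clusters} at time $t$ are the unions of the holes in each class, lifted to $\C$, magnified by $1/(a\eps_t)$, and listed in uniformly random order.
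\end{df}

We shall see that the lifts exist with probability tending to one. On the remaining event, all objects that depend on them may be defined arbitrarily. Our main result is the following.

\begin{theo}\label{t_main}
There is a probability measure $\nu$ on clusters, with $q:=\nu[\inr(\Gamma)>1]>0$, such that:
\begin{itemize}
\item[(i)] For every $a>0$, the list of the $a$-clusters converges in total variation, as $t\to\infty$, to $(\Gamma_1,\dots,\Gamma_n)$. Here the $\Gamma_i$ are i.i.d.\ with law $\nu$ and independent of $n$, and given $Z$ the variable $n$ is Poisson with mean $q^{-1}Za^{-4}$.
\item[(ii)] For every $\lambda\geq1$,
\begin{equation}\label{selfsim}
 \nu\big[\Gamma^\lambda\neq\emptyset,\ \lambda^{-1}\Gamma^\lambda\in\cdot\,\big]=\lambda^{-4}\,\nu[\,\cdot\,].
\end{equation}
\end{itemize}
\end{theo}

Since the convergence is in total variation, it applies to all measurable functions of the holes. Call a \emph{size} any measurable, translation invariant function $\sigma$ of bounded planar domains such that $\sigma(\lambda G)=\lambda\sigma(G)$ and $0<\sigma(G)\leq C\diam G$. Examples are the diameter, the square root of the area, the logarithmic capacity $\lcap$, and $\lambda_1^{-1/2}$, where $\lambda_1$ is the principal Dirichlet eigenvalue.

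\begin{cor}\label{c_size}
Let $\sigma$ be a size and let $H_t$ be the hole of largest size at time $t$, with ties broken at random. Then the pair $\big(\sigma(H_t)/\eps_t,\ H_t/\sigma(H_t)\big)$, with the second entry taken up to translations, converges in total variation to a pair $(\xi_\sigma,H_\sigma)$ with independent entries. For some $c_\sigma\in(0,\infty)$,
\[
 \IP[\xi_\sigma\leq u]=\IE\exp(-c_\sigma Zu^{-4}),\qquad u>0.
\]
\end{cor}

For instance, there are $c_1,c_2>0$ such that, for all $x>0$,
\begin{align*}
 \IP\big[\text{all holes have area at most }x\eps_t^2\big]&\to\IE\exp(-c_1Zx^{-2}),\\
 \IP\big[\lambda_1(\T\setminus W[0,t])\geq x\eps_t^{-2}\big]&\to\IE\exp(-c_2Zx^{2}).
\end{align*}
Eigenvalues below $x\eps_t^{-2}$ come only from holes of diameter at least $c\eps_t/\sqrt x$. So Theorem~\ref{t_main} also shows that the whole Dirichlet spectrum, multiplied by $\eps_t^2$, converges as a point process.

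To identify $\nu$, we recall the Brownian random interlacement $\BRI(\alpha;b)$ of~\cite{CP20}. A Wiener moustache is a pair of independent Brownian motions conditioned to avoid the unit disk, started from a common uniform point of its boundary. Take independent moustaches and dilate them by the points of a Poisson process on $[b,\infty)$ with intensity $2\alpha\,d\rho/\rho$. Their union is $\BRI(\alpha;b)$. By Proposition~2.11 of~\cite{CP20} and scaling, for compact $A$,
\begin{equation}\label{vacant}
 \IP[A\cap\BRI(\alpha;b)=\emptyset]=b^{2\alpha}\lcap\big(A\cup\overline{\B(b)}\big)^{-2\alpha}.
\end{equation}
For $b<b'$ and $\alpha=1$, the Poisson process has no point in $[b,b')$ with probability $(b/b')^2$. Therefore
\[
 \M=\lim_{b\downarrow0}\,b^{-2}\,\IP[\BRI(1;b)\in\cdot\,]
\]
exists as an increasing limit. It is a $\sigma$-finite version of the critical interlacement, with no distinguished vacant disk.

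Given any family of paths, let $V$ be the union of those components of the complement of their trace that have diameter greater than $1$. The \emph{root} of a nonempty bounded set is the leftmost point of its closure (the lowest one, in case of a tie). Define
\[
 \A(\rho)=\big\{V\cap\B(\rho)\text{ is nonempty and its root belongs to }\B(1/8)\big\}.
\]
Finally, let $\mu$ be Werner's conformally invariant measure on simple loops~\cite{Wer08}, that is, the $\mathrm{SLE}_{8/3}$ loop measure. We identify a loop with the domain it bounds.

\begin{theo}\label{t_BRI}
\begin{itemize}
\item[(i)] As $\rho\to\infty$, the law of the cluster $V\cap\B(\rho)$ under $\M[\,\cdot\mid\A(\rho)]$ converges to $\nu$ in total variation.
\item[(ii)] If a measurable set of domains is $\mu$-null and invariant under translations and dilations, then $\nu$-a.s.\ no component of the cluster belongs to it. The same holds for each limiting shape $H_\sigma$.
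\end{itemize}
\end{theo}

We do not compute the constants $q$ and $c_\sigma$, and we do not study the joint law of the positions of the clusters on the torus.

In Section~\ref{s_aux} we construct $\nu$ from a Poisson soup of excursions in a large disk. Section~\ref{s_proofs} contains the passage to the torus and the proofs of the statements above.

\section{Some auxiliary facts}\label{s_aux}

Positive constants $c,C$ may change from line to line. Statements involving a level $k$ or $K$ are made for all large enough values of it; levels are real unless stated otherwise. We put $\eta=1/20$ and, with a constant $r_0\in(0,1)$ chosen below,
\[
 r_k=r_0e^k,\qquad \B_k=\B(r_k),\qquad g_k=\ln^2k,\qquad \OO_k=\B_{k-2g_k}.
\]
The set $V$ shrinks when paths are added, and $V\cap\B(x,r)$ is determined by the trace in $\B(x,r+2)$. Let
\[
 D_y=\{V\cap\B(y,1/8)\neq\emptyset\},\qquad D=D_0,\qquad \A_k=\A(r_{k-2g_k}).
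\]
The events $\A_k$ decrease with $k$ and are contained in $D$. Let $S_y$ be the set of paths having a piece that stays in the annulus $\{w:1/8<|w-y|<3/8\}$ and separates its boundary circles. On $D_y$, no path belongs to $S_y$.

Let $\n_k$ be the Brownian excursion measure in $\B_k$, normalized so that the excursions hitting $\B_j$ have mass $1/(k-j)$. Such an excursion hits $\partial\B_j$ at a uniform point and continues as a Brownian motion. Up to time parametrization, $\n_k$ is invariant under the conformal automorphisms of $\B_k$; see \cite[Chapter~5]{Law05}. The \emph{soup} $\IP_{k,\ell}$ is the Poisson process of excursions with intensity $\ell\n_k$.

For $y\in\B_{k-1}$, the excursions hitting $\partial\B(y,1/4)$ have mass $1/(\ln r_k+O(1))$. From that circle, a Brownian motion has a fixed positive chance to realize $S_y$ before leaving the annulus. If it fails, it returns to the circle with probability $1-O(1/\ln r_k)$. Hence $\n_k(S_y)\geq1/(\ln r_k+C_0)$ with an absolute constant $C_0>0$. We choose $r_0=e^{-C_0}$, so that
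\begin{equation}\label{nS}
 \n_k(S_y)\geq\frac1k\quad(y\in\B_{k-1}),\qquad
 \n_k(S_0\cap S_y)\leq\frac{Cg_k}{k^2}\quad(y\in\B_{k-1}\setminus\B_{k-8g_k}).
\end{equation}
For the second bound, note that the excursion has to hit one of the disks $\B(1)$, $\B(y,1)$, which has mass $O(1/k)$, and then the other one, which has probability $O(g_k/k)$.

\subsection{Local times and decoupling}

By a \emph{system of level $K$} we mean either a soup $\IP_{K,\ell}$, or finitely many independent Brownian motions started at given points of $\partial\B_K$ and stopped on a larger concentric circle. For $k\leq K$, let $\ell_k$ be one half of the total semimartingale local time of the logarithm of the modulus at the value $\ln r_k$; for the soup, $\ell_K=\ell$. Put
\[
 R_k=\sqrt{2\ell_k},\qquad z_k=R_k-2k,\qquad \F_k=\sigma(\ell_u,\ k\leq u\leq K).
\]

We use some standard consequences of the skew-product representation, It\^o's excursion theory and the Ray--Knight theorem~\cite{RY99}. Given $\F_k$, the inward excursions from $\partial\B_k$, each taken up to a rotation, form a Poisson process with intensity $\ell_k\n_k$. As the level decreases, $R$ evolves as a Bessel process of dimension $0$. For $j<k$ and $u,x>0$,
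\begin{equation}\label{RK}
 \IE[e^{-\ell_j/u}\mid\F_k]=e^{-\ell_k/(u+k-j)},\qquad
 \IP[R_j-R_k\geq x\mid\F_k]\leq e^{-x^2/(2(k-j))};
\end{equation}
the inequality holds because the drift of $R$ is negative. Since $S_0$ is rotation invariant, \eqref{nS} gives
\begin{equation}\label{onept}
 \IP[D\mid\F_k]\leq e^{-\ell_k/k}.
\end{equation}

The next lemma is a variant of a well-known estimate; compare Lemma~3.1 of~\cite{CoP25}.

\begin{lem}\label{l_dec}
Let $g=g_k$ and $\delta=Cge^{-g}$, with $C$ large enough.
\begin{itemize}
\item[(i)] In a system of level at least $k$, consider the inward excursions from $\partial\B_k$ that hit $\B_{k-g}$, from their hitting times on, and let $m$ be their number. Given $\F_k$, the law of this collection has density between $(1-\delta)^m$ and $(1+\delta)^m$ with respect to its law under $\IP_{k,\ell_k}$.
\item[(ii)] Run a Brownian motion from $\partial\B_k$ until it hits $\partial\B_{k+g}$. Conditioning on its endpoint multiplies the law of the path up to its last visit to $\partial\B_k$ by a density in $[1-\delta,1+\delta]$.
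\end{itemize}
\end{lem}

\begin{proof}
Consider an excursion from one boundary circle of an annulus of modulus $g$, conditioned to reach the other circle and stopped there. Its log-radial part is a three-dimensional Bessel process run from $0$ until the hitting time $T$ of $g$. The Fourier coefficients of its angular increment are $\IE e^{-j^2T/2}=jg/\sinh(jg)$. So this increment has density $1+O(ge^{-g})$ with respect to the uniform law.

Part (ii) follows from the last exit decomposition and Bayes' formula. For (i), $m$ is Poisson with mean $\ell_k/g$ under both laws. Condition on $m$ and on all the other pieces of the paths (excursions from $\partial\B_k$ being taken up to rotation), and reveal the $m$ excursions in chronological order. Each has a known starting point and is otherwise independent of what has been revealed. So it hits $\partial\B_{k-g}$ with conditional density in $[1-\delta,1+\delta]$, and then continues as a Brownian motion.
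\end{proof}

Let $\Phi$ be a function of the trace in $\B_{k-g_k}$ with $0\leq\Phi\leq\one_D$. Then
\begin{equation}\label{markov}
 \big|\IE[\Phi\mid\F_k]-\IE_{k,\ell_k}\Phi\big|\leq k^{-10}e^{-\ell_k/k}\qquad\text{on }\{\ell_k\leq k^3\}.
\end{equation}
Indeed, by Lemma~\ref{l_dec}(i) the left-hand side is at most
\[
 \IE_{k,\ell_k}\big[(1+\delta)^m-1;\ \text{no excursion is in }S_0\big]\leq(e^{\delta\ell_k}-1)e^{-\ell_k/k}.
\]

\subsection{Barrier estimates}

Let $\IQ$ be the law under which $(z_u)_{0\leq u\leq K}$ is a Brownian bridge from $0$ to the given value $z_K$, and $R_u=2u+z_u$. Let $0<k<K$, and let $\Psi\geq0$ be a function of $(z_u)_{k\leq u\leq K}$ that vanishes unless $R>0$ on $[k,K]$. Then
\begin{equation}\label{girs}
 \IE\big[e^{-\ell_k/k}\Psi\mid\F_K\big]
 =e^{-\ell_K/K}\,\IQ\Big[\Big(\frac{kR_K}{KR_k}\Big)^{1/2}\exp\Big(-\frac38\int_k^K\frac{du}{R_u^2}\Big)\Psi\Big].
\end{equation}
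To see this, compare both laws with a Brownian motion run backwards from $R_K$. By Girsanov's theorem the Bessel process has density $(R_K/R_k)^{1/2}\exp(-\frac38\int_k^K R_u^{-2}du)$ on positive paths. The bridge has density $(K/k)^{1/2}e^{\ell_K/K-\ell_k/k}$.

A Brownian bridge of length $n$ from $x>0$ to $y>0$ stays positive with probability $1-e^{-2xy/n}$. Fix $d>0$, use \eqref{girs} with $k=d+1$, and restrict to $z_{d+1}\in[1,2]$. We obtain, for $\ell=(2K+z)^2/2$ and $1\leq z\leq K$,
\begin{equation}\label{lower}
 \IP_{K,\ell}\big[\B_d\text{ is unvisited},\ z_u>0\text{ for all }u\in[d+1,K]\big]\geq c(d)\,\frac zK\,e^{-\ell/K}.
\end{equation}
We also need a standard upper bound for a curved barrier, whose short proof we include.

\begin{lem}\label{l_ballot}
Let $1\leq u_0<u_1$ and let $X$ be a Brownian bridge on $[u_0,u_1]$ from $x$ to $y$. Then
\[
 \IP\big[X_u\geq-3u^\eta\text{ for all }u\in[u_0,u_1]\big]\leq C\,\frac{(|x|+u_0^\eta)(|y|+u_1^\eta)}{u_1-u_0}.
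\]
\end{lem}

\begin{proof}
With $n=u_1-u_0$ and $v=u-u_0$ we have $u^\eta\leq u_0^\eta+2n^{\eta-1}v+(v\wedge(n-v))^\eta$. After adding an affine function, it is enough to show that a bridge on $[0,n]$ from $x\geq1$ to $y\geq1$ stays above $-3(v\wedge(n-v))^\eta$ with probability at most $Cxy/n$.

Let $-m$ be its minimum, attained at time $T$, and let $\theta=T\wedge(n-T)$. The probability that $m\leq3$ is at most $2(x+3)(y+3)/n$. Otherwise, our event forces $\theta\geq1$ and $m\leq3\theta^\eta$. The joint density of $(m,T)$ is
\[
 \sqrt{\frac{2n}\pi}\,\frac{(x+m)(y+m)}{(T(n-T))^{3/2}}
 \exp\Big(\frac{(x-y)^2}{2n}-\frac{(x+m)^2}{2T}-\frac{(y+m)^2}{2(n-T)}\Big)
 \leq C\,\frac{(x+m)(y+m)}{n\theta^{3/2}}.
\]
Its integral over that region is at most $C\frac{xy}n\int_1^\infty\theta^{3\eta-3/2}d\theta$, and the last integral is finite.
\end{proof}

\subsection{Other holes around a given one}

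The next two lemmas show that the sign of $z_k$ decides whether there are large holes at level $k$.

\begin{lem}\label{l_high}
Let $g=g_k$. In a system of level at least $k$, for $y\in\overline{\OO_k}\setminus\B_{k-8g}$,
\begin{equation}\label{twopt}
 \IP[D\cap D_y\mid\F_k]\leq e^{-\ell_k/k}e^{-2k-z_k+Cg}\qquad\text{on }\{z_k\geq0\}.
\end{equation}
Moreover, $\IP[D,\ V\cap\OO_k\not\subset\B_{k-8g}\mid\F_k]\leq k^{-10}e^{-\ell_k/k}$ on $\{z_k\geq k^\eta\}$.
\end{lem}

\begin{proof}
By Lemma~\ref{l_dec}(i) and \eqref{nS}, the probability in \eqref{twopt} is at most
\[
 \exp\big(-\ell_k\n_k(S_0\cup S_y)+\delta\ell_k\big)\leq e^{-\ell_k/k}\exp\Big(-\frac{\ell_k}k\Big(1-\frac{Cg}k\Big)\Big).
\]
Now use $\ell_k/k\geq2k+2z_k$. For the second claim, cover $\OO_k\setminus\B_{k-8g}$ by $Ce^{2k}$ disks of radius $1/8$.
\end{proof}

\begin{lem}\label{l_low}
In a system of level at least $k$, we have $\IP[\A_k\mid\F_k]\leq2k^{-10}e^{-\ell_k/k}$ on $\{z_k\leq-k^\eta\}$.
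\end{lem}

\begin{proof}
Write $g=g_k$. For $y\in\OO_k$, let $\varphi_y$ be an automorphism of $\B_k$ sending $y$ to $0$. It preserves the law of the soup and changes distances in $\OO_k$ by a factor $1+o(1)$. We first show that, for $\ell\leq(2k+1)^2/2$,
\begin{equation}\label{second}
 \IP_{k,\ell}[\text{some disk of radius $2$ centered in $\OO_k$ is unvisited}]\geq e^{-C_1g}.
\end{equation}
By monotonicity, take $\ell=(2k+1)^2/2$. Choose $d$ with $r_d=4$. For $y\in\Z^2\cap\B_{k-3g}$, let $I_y$ be the event that the image of the soup under $\varphi_y$ satisfies the event in \eqref{lower}, with $K=k$. On $I_y$ the disk $\B(y,2)$ is unvisited. By \eqref{lower} and \eqref{onept}, $ck^{-1}e^{-2k}\leq\IP[I_y]\leq e^{-2k}$.

On $I_y\cap I_{y'}$, the image soup satisfies $D\cap D_w$, where $w=\varphi_y(y')\in\OO_k$. If $|w|$ exceeds a large constant, take $j\leq k$ with $w\in\partial\OO_j$. Since $z_j>0$ for the image soup, \eqref{twopt} and \eqref{RK} bound $\IP[I_y\cap I_{y'}]$ by $e^{-\ell/k}e^{-2j+Cg}$. So in all cases
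\[
 \IP[I_y\cap I_{y'}]\leq e^{-2k+Cg}(1+|y-y'|)^{-2}.
\]
Hence $\sum_y\one_{I_y}$ has mean at least $e^{-Cg}$ and second moment at most $e^{Cg}$, which proves \eqref{second}.

Now consider $\IP_{k,\ell}$ with $\sqrt{2\ell}\leq2k-k^\eta$. Let $r$ be the radius of $\OO_k$ and $\B^*=\B(-r/2,r/4)$. We claim that
\begin{equation}\label{boost}
 \IP_{k,\ell}[V\cap\B^*=\emptyset]\leq k^{-10}.
\end{equation}
Put $j=k-(C_1+4)g$. Choose $n\asymp e^{(2C_1+2)g}$ points $y_i$ such that the disks $\varphi_{y_i}^{-1}(\B_{j+g_j})$ have disjoint closures and lie in $\B^*$. For the image soup under $\varphi_{y_i}$, call a \emph{crossing} a piece of path that runs from a hitting of $\partial\B_j$ to the next visit to $\partial\B_{j+g_j}$. Let $N_i$ be the number of successive crossings. Given $\ell_{j+g_j}$, it is Poisson with mean $\ell_{j+g_j}/g_j$. By \eqref{RK}, $R_{j+g_j}\leq2j-k^\eta/2$ except with probability $e^{-ck^{2\eta}/g}$. A Poisson tail bound then gives
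\[
 \IP[N_i>2j^2/g_j]\leq2e^{-ck^{2\eta}/g}.
\]

Condition on everything but the crossings of these $n$ annuli. They are then independent Brownian paths conditioned on their endpoints. If $N_i\leq2j^2/g_j$, Lemma~\ref{l_dec}(ii) removes the conditioning in the $i$th disk at the cost of a factor $2$. This leaves a system of level $j$ in which $\ell_j$ is a sum of $N_i$ independent exponential variables of mean $g_j$. So $\ell_j\leq2j^2$ with probability at least $1/2$. By Lemma~\ref{l_dec}(i) and \eqref{second} at level $j$, the $i$th disk meets $V$ with conditional probability at least $ce^{-C_1g}$, through an event that depends only on its own crossings. The probability in \eqref{boost} is therefore at most $2ne^{-ck^{2\eta}/g}+(1-ce^{-C_1g})^n\leq k^{-10}$.

Finally, $\A_k\subset D\cap\{V\cap\B^*=\emptyset\}$. The first event on the right is decreasing and the second is increasing. The Harris--FKG inequality \cite[Theorem~20.4]{LP18}, \eqref{onept} and \eqref{boost} give $\IP_{k,\ell}[\A_k]\leq k^{-10}e^{-\ell/k}$. We conclude by \eqref{markov}.
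\end{proof}

\subsection{The law of a cluster}

\begin{prop}\label{p_local}
Let $K$ be an integer and $\ell=(2K+z)^2/2$.
\begin{itemize}
\item[(i)] If $-K^\eta<z\leq2K^{1/5}$, then $\IP_{K,\ell}[\A_K]\leq CK^{-4/5}e^{-\ell/K}$.
\item[(ii)] There is a finite measure $\bar\nu$ on clusters such that, as $K\to\infty$,
\[
 \frac Kz\,e^{\ell/K}\,\IP_{K,\ell}[\A_K,\ V\cap\OO_K\in\cdot\,]\to\bar\nu
\]
in total variation, uniformly in $K^{1/5}\leq z\leq K^{3/4}$.
\item[(iii)] For every $\lambda>0$, we have $\bar\nu[\inr(\Gamma)>\lambda]>0$.
\end{itemize}
\end{prop}

We write $|\bar\nu|$ for the total mass of $\bar\nu$, and define $\nu=\bar\nu/|\bar\nu|$.

\begin{proof}
Assume $-K^\eta<z\leq K^{3/4}$, write $\IP=\IP_{K,\ell}$, and put
\[
 p=\frac{z\vee K^{1/5}}K\,e^{-\ell/K},\qquad G_k=\{z_u\geq-3u^\eta\text{ for all }u\in[k,K]\}.
\]
On $G_k$, the weight in front of $\Psi$ in \eqref{girs} is at most $2$. Under $\IQ$, the variable $z_k$ is Gaussian, with variance at most $k$ and mean at most $k^{3/4}$ in absolute value. Lemma~\ref{l_ballot} gives $\IQ[G_k\mid z_k]\leq C(|z_k|+k)(z\vee K^{1/5})/K$ for $k\leq K/2$, and this bound is trivial for $k>K/2$. Thus
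\begin{equation}\label{basic}
 \IE[e^{-\ell_k/k};G_k]\leq Ckp,\qquad \IE[e^{-\ell_k/k};G_k,\ z_k>k]\leq Ce^{-ck}p .
\end{equation}

\emph{Bad levels.} For a large integer $b$, let
\[
 \EE_b=D\cap\bigcap_{k=b}^K\big(\A_k\cup\{z_k>0\}\big).
\]
This event contains $\A_K$. Call an integer $k\in[b,K]$ \emph{bad} if one of the following holds:
\begin{itemize}
\item[(a)] $z_k\leq-k^\eta$;
\item[(b)] $z_k\geq k^\eta$ and $V$ meets $\OO_k\setminus\OO_{k-1}$;
\item[(c)] $k<K$ and $|z_u-z_{k+1}|>k^\eta$ for some $u\in[k,k+1]$.
\end{itemize}
If no integer in $[k,K]$ is bad, then $G_k$ holds.

Suppose that $\EE_b$ holds and $k$ is the largest bad integer. If (c) fails, then $G_k$ holds, and in case~(a) so does $\A_k$. By Lemmas~\ref{l_high} and~\ref{l_low} and \eqref{basic}, this has probability at most $Ck^{-9}p$. If (c) holds, then so does $G_{k+1}$, and by \eqref{basic} we may assume that $z_{k+1}\leq k+1$. The conditional probability of (c) given $\F_{k+1}$ is then at most $Ce^{-ck^{2\eta}}$. So \eqref{onept}, the Cauchy--Schwarz inequality and \eqref{RK} give
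\[
 \IP[D,\text{(c)}\mid\F_{k+1}]\leq Ce^{-ck^{2\eta}}e^{-\ell_{k+1}/(k+2)}\leq k^{-10}e^{-\ell_{k+1}/(k+1)}.
\]
Using \eqref{basic} again and summing over $k$, we obtain
\begin{equation}\label{nobad}
 \IP[\EE_b,\text{ some integer in $[b,K]$ is bad}]\leq Cb^{-8}p .
\end{equation}
Also, $\IP[D\cap G_b]\leq Cbp$ by \eqref{onept} and \eqref{basic}. Fixing $b$, we get $\IP[\A_K]\leq Cp$, which proves (i).

\emph{Repulsion.} From now on $z\geq K^{1/5}$. Let $s=b^{40}$ and $K\geq2s$. For an integer $j\in[s,K)$, let $f_j$ be the maximum on $[-3j^\eta,2j^\eta]$ of the $\IQ$-density of $z_j$. Condition on $z_j$ and apply Lemma~\ref{l_ballot} on $[b,j]$ and on $[j,K]$. This gives
\[
 \IQ[G_b,\ z_j<2j^\eta]\leq Cj^\eta f_j\cdot\frac{bj^\eta}j\cdot\frac{j^\eta z}{K-j}.
\]
For $j\leq K/2$ we have $f_j\leq Cj^{-1/2}$, and these terms add up to at most $Cbs^{3\eta-1/2}z/K$. For $j>K/2$ and $i=K-j$ we have $f_j\leq Ci^{-1/2}e^{-cz^2/i}$. Since $\sum_ii^{-3/2}e^{-cz^2/i}\leq C/z$, these terms add up to at most $CbK^{3\eta-1}\leq CbK^{-1/20}z/K$. By \eqref{onept} and \eqref{girs} at level $b$,
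\begin{equation}\label{repulsion}
 \IP\big[D,\ G_b,\ z_j<2j^\eta\text{ for some integer }j\in[s,K]\big]\leq Cp/b.
\end{equation}

Let $G^+=\{z_u>0\text{ for all }u\in[s,K]\}$. If no level is bad and $z_j\geq2j^\eta$ for all integers $j\in[s,K]$, then $G^+$ holds and $V\cap\OO_K=V\cap\OO_s$. So \eqref{nobad} and \eqref{repulsion} yield
\begin{equation}\label{localize}
 \IP\big[\EE_b\setminus(G^+\cap\{V\cap\OO_K\subset\OO_s\})\big]\leq Cp/b .
\end{equation}

\emph{Convergence.} Both $\A_K$ and $\A_s\cap G^+$ are contained in $\EE_b$. By \eqref{localize}, the measures
\[
 \IP[\A_K,\ V\cap\OO_K\in\cdot\,]\qquad\text{and}\qquad\IP[\A_s,\ G^+,\ V\cap\OO_s\in\cdot\,]
\]
differ by at most $Cp/b$ in total variation. In the second one, condition on $\F_s$ and replace the conditional law by $\IP_{s,\ell_s}$. By \eqref{markov}, \eqref{onept} and \eqref{basic}, the error is $O(s^{-9}p)$. Next apply \eqref{girs} with $k=s$. On $G^+$ its exponential factor lies in $[e^{-1/s},1]$, and we drop it with error $O(p/s)$.

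We have $\IQ[G^+\mid z_s=x]=1-e^{-2xz/(K-s)}$ for $x>0$. Since $z/K\to0$, dominated convergence shows that the resulting measure, divided by $p$, converges in total variation and uniformly in $z$ to
\[
 \bar\nu_b=\int_0^\infty2x\Big(\frac{2s}{2s+x}\Big)^{1/2}e^{\ell(x)/s}\,\IP_{s,\ell(x)}[\A_s,\ V\cap\OO_s\in\cdot\,]\,\frac{e^{-x^2/(2s)}}{\sqrt{2\pi s}}\,dx .
\]
Here $\ell(x)=(2s+x)^2/2$, and the domination comes from \eqref{onept}. So, for each large $b$, the measure in (ii) is eventually within $C/b$ of $\bar\nu_b$, which depends on neither $K$ nor $z$. It follows that $(\bar\nu_b)$ is a Cauchy sequence and that (ii) holds with its limit.

\emph{Positivity.} Let $\lambda\geq1$ and $\B'=\B(\lambda,\lambda)$. Let $\B''$ be a larger concentric disk, so close to $\B'$ that the points of its closure with nonpositive real part lie in $\B(1/8)$. Choose $d$ with $\B''\subset\B_d$. For $b\geq d+1$, the event in \eqref{lower} is contained in $\EE_b$. By \eqref{localize}, we can fix $b$ so large that
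\[
 \IP[\B'\text{ is unvisited},\ V\cap\OO_K\subset\OO_s]\geq c(d)p/2 .
\]
Given that $\B'$ is unvisited, the soup is still a Poisson process. The events $\{V\cap\OO_K\subset\OO_s\}$ and $\{V\cap\OO_s\subset\B''\}$ are increasing.

The second of them has conditional probability bounded below uniformly in $K$ and $z$, because one excursion can enforce it. Ask the excursion to hit $\B_s$, which has mass at least $1/K$. Before leaving $\B_{s+1}$, let it avoid $\B'$, surround $\B'$ inside $\B''$, and leave no component of diameter greater than $1$ that meets $\OO_s\setminus\B''$. By the support theorem this has probability bounded below. Then let it reach $\partial\B_K$ without returning to $\B_s$, which has probability at least $1/K$. Such excursions have intensity at least $c\ell/K^2\geq c$.

By the Harris--FKG inequality, $\B'\subset V\cap\OO_K\subset\B''$ with probability at least $cp$, where $c>0$ depends only on $\lambda$. On this event $\A_K$ holds and $\inr(V\cap\OO_K)\geq\lambda$. This proves (iii).
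\end{proof}

Our last auxiliary fact is that $\A_K$ rarely occurs outside the range of Proposition~\ref{p_local}(ii). For an integer $K$ and $g=g_K$, let
\[
 \RR_K=\big\{2K^{1/5}\leq z_K\leq K^{2/3}\big\}\cap\big\{V\cap\B_{K+g+2}\subset\B_{K-3g}\big\}.
\]

\begin{lem}\label{l_reg}
Consider a mixture of systems of level $K'\geq4K/3$. Suppose that $\IE e^{-\ell_{K'}/(K'+v)}\leq\Lambda e^{2v}$ for all $v\geq0$. Then $\IP[\A_K\setminus\RR_K]\leq C\Lambda K^{-11/10}$.
\end{lem}

\begin{proof}
By \eqref{RK}, $\IE e^{-\ell_j/(j+v)}\leq\Lambda e^{2v}$ for all $0<j\leq K'$. We distinguish four cases.

If $z_K>K^{2/3}$, take $v=K^{2/3}/2$. Then $\ell_K\geq2(K+v)^2$, so $e^{-\ell_K/K}\leq e^{-\ell_K/(K+v)}e^{-2v-2v^2/K}$. By \eqref{onept}, this case contributes at most $\Lambda e^{-K^{1/3}/2}$.

The case $z_K\leq-K^\eta$ contributes at most $2\Lambda K^{-10}$, by Lemma~\ref{l_low}.

If $-K^\eta<z_K<2K^{1/5}$, then $\IP[\A_K\mid\F_K]\leq CK^{-4/5}e^{-\ell_K/K}$ by \eqref{markov} and Proposition~\ref{p_local}(i). Apply \eqref{girs} between the levels $K$ and $K'$. Under the bridge law, $z_K$ is Gaussian with variance at least $K/4$. Therefore
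\begin{align*}
 \IE\big[e^{-\ell_K/K};\,|z_K|\leq2K^{1/5}\big]
 &\leq CK^{-3/10}\,\IE\big[(R_{K'}/K')^{1/2}e^{-\ell_{K'}/K'}\big]\\
 &\leq CK^{-3/10}\,\IE e^{-\ell_{K'}/(K'+1)} .
\end{align*}
So this case contributes at most $C\Lambda K^{-11/10}$.

In the remaining case, $z_K\geq2K^{1/5}$ and $V$ meets $\B_{K+g+2}\setminus\B_{K-3g}$. For $k=K+4g$, this annulus is contained in $\OO_k\setminus\B_{k-8g_k}$. The part where $z_k\geq k^\eta$ contributes at most $\Lambda k^{-10}$, by Lemma~\ref{l_high}. If $z_k<k^\eta$, then $R_K-R_k\geq K^{1/5}$, and in particular $e^{-\ell_K/K}\leq e^{-\ell_k/k}$. By \eqref{onept} and \eqref{RK}, this part contributes at most $\Lambda e^{-cK^{2/5}/g}$.
\end{proof}

\section{Proofs of the main results}\label{s_proofs}

\begin{proof}[Proof of Theorem~\ref{t_main}]
Fix $a>0$; constants may now depend on $a$. Magnify the torus by the factor $e^L=1/(a\eps_t)$, without rescaling time. The set $V$ of the path $W[0,t]$ is then the union of the $a$-clusters $\Gamma_i$, and
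\begin{equation}\label{tL}
 \pi t=2L^2-L\ln L+O(L).
\end{equation}
Let $K=L/2+O(1)$ be an integer, and let $g=g_K$ and $\beta=\eps_t^{1/10}$. The distance at which holes are linked is of order $r_K$. Let $\widehat\B$ be the disk around the origin whose radius before magnification is $\eps_t^{1/5}$. For a set or an event defined around the origin, we add ``$(x)$'' to denote its analogue around $x$. The law of $W$ is translation invariant.

\medskip
\emph{Step 1: reduction to systems.} Let $L/3\leq k\leq3L/4$, and let $\ell_k(s)$ be the local time of Section~\ref{s_aux} accumulated by $W$ up to time $s$. On the unit torus, take a solution of $\Delta\psi=2\pi(\delta_0-1)$. Replace its singular part $\ln|y|$ near the origin by $\ln(|y|\vee r_ke^{-L})$. Given $u\geq L/3$, add a constant so that the resulting function $\psi$ has minimum $u$. Then $\max\psi\leq u+L-k+C$.

By the It\^o--Tanaka formula, $\psi(W_s)-\ell_k(s)+\pi s$ is a martingale. It follows that
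\[
 \psi(W_s)\exp\big(-\ell_k(s)/u+\pi s/\max\psi\big)
\]
is a supermartingale. Taking $u=k+v$ and using \eqref{tL}, we get
\begin{equation}\label{laplace}
 \IE e^{-\ell_k(t)/(k+v)}\leq Ce^{-\pi t/(L+v)}\leq CLe^{-2L+2v},\qquad v\geq0.
\end{equation}
The martingale also shows that $\ell_k(t+1)$ has mean at most $CL^2$ from every starting point.

Split the path into successive crossings from $\partial\B_k$ to $\partial\B_{k+g_k}$ and the remaining \emph{outer pieces}. Given the outer pieces, the crossings are independent Brownian paths conditioned on their endpoints. Let $t_k\geq t$ be the time at which the total duration of the outer pieces reaches $t$. The number $N$ of crossings before $t_k$ is a function of the outer pieces. We have
\begin{equation}\label{clock}
 \IP[t_k>t+\beta]+\IP[N>L^5]\leq Ce^{-cL^2}.
\end{equation}
Indeed, by Khas'minskii's lemma, an additive functional with mean at most $m$ from every starting point exceeds $x$ with probability at most $2e^{-x/(2m)}$. Apply this to the time spent in $\B_{k+g_k}$ before $t+1$, with $m=\eps_t^{2/5}$ and $x=\beta$, and to $\ell_k(t+1)$, with $x=L^4$. Finally, the local times of the successive crossings are independent exponential variables of mean $g_k$.

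Let $\widetilde\IP$ be obtained by keeping the outer pieces and replacing the $N$ crossings by unconditioned Brownian paths with the same starting points. Under $\widetilde\IP$, given the outer pieces, they form a system of level $k$. By Lemma~\ref{l_dec}(ii) and \eqref{clock},
\begin{equation}\label{tilde}
 \IE\Psi=(1+o(1))\,\widetilde\IE\Psi+O(e^{-cL^2}),
\end{equation}
uniformly over $[0,1]$-valued functions $\Psi$ of the outer pieces and of the $N$ crossings up to their last visits to $\partial\B_k$. The $N$ crossings carry the local time $\ell_k(t_k)\geq\ell_k(t)$. So, by \eqref{laplace}, the mixture $\widetilde\IP$ with $k=3L/4$ satisfies the hypothesis of Lemma~\ref{l_reg} with $\Lambda=CLe^{-2L}$.

Let $U^0$ be the event that $W_0$ and $W[t,t+\beta]$ lie outside $\widehat\B$. On $U^0\cap\{t_k\leq t+\beta\}$, the trace and the local times of $W[0,t]$ in $\B_k$ are those of the $N$ crossings. We conclude that
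\begin{equation}\label{first}
 \IP[(\A_K\cap U^0)\setminus\RR_K]\leq CL^{-1/10}e^{-2L},\qquad \IP[D]\leq CLe^{-2L}.
\end{equation}
For the second bound, use \eqref{onept} and the construction for time $t-1$, whose crossings are part of $W[0,t]$ except on an event controlled by \eqref{clock}. Note that \eqref{tL} is not affected by bounded shifts of $t$.

\medskip
\emph{Step 2: the clusters are small and isolated.} By \eqref{first}, the $1/8$-neighborhood of $V$ has expected area at most $CL$. So, with probability tending to one, $V$ is covered by $L^2$ unit disks. The same is true for the path $W[1,t-1]$. Given that path, the laws of $W_0$ and of $W_t$ on $\T$ have bounded densities. Moreover, with probability tending to one $W$ moves by less than $\beta^{1/3}$ (before magnification) during $[t-\beta,t+2\beta]$. Hence, with probability tending to one,
\begin{equation}\label{away}
 \begin{gathered}
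 \text{the set $V$ at time $t-\beta$ is farther than twice the radius of $\widehat\B$}\\
 \text{from $W_0$ and from $W[t-\beta,t+2\beta]$.}
 \end{gathered}
\end{equation}

From now on we use the decomposition of Step 1 with $k=K$. Let $\mathcal X$ be the set of points $x$ such that $t_K(x)>t+\beta$, or such that $\A_K(x)$ and $U^0(x)$ hold but $\RR_K(x)$ fails. By \eqref{clock} and \eqref{first}, its area tends to $0$ in probability. Suppose that this area is less than $\pi/64$, that \eqref{away} holds, and that $V$ is covered by $L^2$ unit disks.

Each cluster $\Gamma_i$ then has diameter at most $CL^2r_K$. So it lifts to the plane and has a root $\xi_i$. For $x\in\B(\xi_i,1/8)$, the disk $\OO_K(x)$ meets no other cluster, so $\A_K(x)$ holds. By \eqref{away}, $U^0(x)$ holds too. One such $x$ is not in $\mathcal X$. Then $\RR_K(x)$ shows that $\Gamma_i\subset\B_{K-3g}(x)$, while all other clusters avoid $\B_{K+g+2}(x)$. Consequently, for every $x$ within distance $1$ of $\Gamma_i$,
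\begin{equation}\label{isolated}
 V\cap\OO_K(x)=\Gamma_i,\qquad V\setminus\B_{K+g+1}(x)=V\setminus\Gamma_i .
\end{equation}
In particular, $\A_K(x)$ holds exactly when $x$ lies in one of the disks $\B(\xi_i,1/8)$.

\medskip
\emph{Step 3: resampling one cluster.} Let $U$ be the event that $W_0\notin\widehat\B$ and that, during the time interval $[t_K-\beta,t_K+\beta]$, the path avoids $\widehat\B$ and $V\setminus\B_{K+g+1}$ does not change. This event is a function of the outer pieces. So is $V_{\rm far}$, the value of $V\setminus\B_{K+g+1}$ at time $t_K$. On $U\cap\{t_K\leq t+\beta\}$, the event $U^0$ holds and $V_{\rm far}$ is also the value at time $t$.

Let $F(\Gamma,A)\in[0,1]$ be a function of a cluster $\Gamma$ and of a subset $A$ of the torus, invariant under translations of $A$. Define
\[
 Y(F)=\frac{64}\pi\int\one_{U(x)\cap\A_K(x)\cap\RR_K(x)}\,F\big(V\cap\OO_K(x),\,V\setminus\B_{K+g+1}(x)\big)\,dx .
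\]
Under \eqref{away}, $U(x)$ holds for all $x\notin\mathcal X$ within distance $1$ of $V$. So Step 2 gives
\begin{equation}\label{Ysum}
 Y(F)-\sum_iF(\Gamma_i,V\setminus\Gamma_i)\to0\quad\text{in probability},
\end{equation}
with an error bound that does not depend on $F$.

Let $I=[K^{1/5},K^{2/3}]$, and define a measure $\J=\J_t$ by
\[
 \J(h)=\frac{64}\pi e^{2L}\,\widetilde\IE\Big[h(V_{\rm far})\,\frac{z_K}K\,e^{-\ell_K/K};\ U,\ z_K\in I\Big].
\]
We compute $\IE Y(F)$ by translation invariance. By \eqref{clock} and \eqref{first}, we may replace $\RR_K$ by the larger event $\{z_K\in I\}$, with error $o(1)$. Next we pass to $\widetilde\IP$ by \eqref{tilde} and condition on the outer pieces and on $\ell_K$. Then \eqref{markov} and Proposition~\ref{p_local}(ii) show that, uniformly over $0\leq F(\Gamma,A)\leq h(A)\leq1$,
\begin{equation}\label{resample}
 \IE Y(F)=(\bar\nu\otimes\J)(F)+o\big(1+\J(h)\big).
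\end{equation}

We will not need to evaluate $\J$. It will be enough to bound it through \eqref{resample} and the following observation. If $\A_K(x)$ and $\A_K(x')$ hold and $|x-x'|<r_{K-2g}/2$, then $V\cap\OO_K(x)$ and $V\cap\OO_K(x')$ have the same root. Indeed, the root of each of these sets lies in the closure of the other.

\medskip
\emph{Step 4: independence and tightness.} Fix $n\geq1$. Let $h_n(A)$ be the indicator that $A$ can be covered by $n$ disks of radius $r_{K-2g}$. If the integrand of $Y(h_n)$ is nonzero somewhere, then $V$ is covered by $n+1$ such disks. The observation gives $Y(h_n)\leq Cn$, so $\J(h_n)$ is bounded by \eqref{resample}.

For $F\leq h_n$, put $\bar F(\Gamma,A)=\int F(\Gamma',A)\,\nu(d\Gamma')$. The functions $F$ and $\bar F$ have the same integral under $\bar\nu\otimes\J$. Hence $\IE Y(F)-\IE Y(\bar F)\to0$, uniformly in $F$. Let $\phi$ be a $[0,1]$-valued function of $n$ clusters. If $A$ consists of exactly $n-1$ clusters, each of diameter at most $2r_{K-3g}$, let $F(\Gamma,A)$ be $1/n$ times the average of $\phi(\Gamma,\cdot)$ over their orderings. Otherwise let $F=0$. By \eqref{Ysum} and bounded convergence,
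\[
 \IE\Big[\phi(\Gamma_1,\dots,\Gamma_n)-\int\phi(\Gamma,\Gamma_2,\dots,\Gamma_n)\,\nu(d\Gamma);\ n_t(a)=n\Big]\to0,
\]
uniformly in $\phi$. By exchangeability we can integrate out the $n$ coordinates one after another. Thus
\begin{equation}\label{iid}
 \IP\big[n_t(a)=n,\ (\Gamma_1,\dots,\Gamma_n)\in\cdot\,\big]-\IP[n_t(a)=n]\,\nu^{\otimes n}\to0\quad\text{in total variation.}
\end{equation}

For tightness, take $h(A)=\one\{\inr(A)\leq\lambda\}$ and $F(\Gamma,A)=\one\{\inr(\Gamma)>\lambda\}h(A)$, with $\lambda\geq1$. If the integrand of $Y(F)$ is nonzero at $x$, then holes of inradius greater than $\lambda$ exist, and all of them lie in $\B_{K-3g}(x)$. By the observation, all such points $x$ are within $1/8$ of one root, so $Y(F)\leq1$. Proposition~\ref{p_local}(iii) and \eqref{resample} show that $\J(h)$ is bounded, and then that $\IE Y(h)\leq C(\lambda)$. On the event $\{\inr(V)\leq\lambda\}$, the sum in \eqref{Ysum} for the function $h$ equals $n_t(a)$. By Markov's inequality and~\eqref{DRZ},
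\[
 \limsup_{t\to\infty}\IP[n_t(a)>n]\leq\frac{C(\lambda)}n+1-\IE\exp\big(-Z(\lambda a)^{-4}\big).
\]
Letting $n\to\infty$ and then $\lambda\to\infty$ shows that $n_t(a)$ is tight.

\medskip
\emph{Step 5: self-similarity.} For $\lambda\geq1$, let $p(\lambda)=\nu[\Gamma^\lambda\neq\emptyset]$, which is positive by Proposition~\ref{p_local}(iii). By Step 2, with probability tending to one the $\lambda a$-clusters are the nonempty sets $\lambda^{-1}\Gamma_i^\lambda$. By \eqref{DRZ}, $\liminf\IP[n_t(\lambda a)\geq1]>0$. Compare \eqref{iid} for $a$ and for $\lambda a$, using tightness. We find that the conditional law under $\nu$ of $\lambda^{-1}\Gamma^\lambda$, given that it is nonempty, is $\nu$.

Therefore $p$ is multiplicative. It is also monotone, and tends to $0$ because clusters are bounded. So $p(\lambda)=\lambda^{-\theta}$ for some $\theta\in(0,\infty)$. Moreover, $n_t(a)$ is asymptotically a binomial thinning of $n_t(a/2)$ with parameter $2^{-\theta}$. The latter variable is tight and is nonzero with probability bounded below. Hence
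\begin{equation}\label{oneclust}
 \liminf_{t\to\infty}\IP[n_t(a)=1]>0 .
\end{equation}

To find $\theta$, let $h_0(A)=\one\{A=\emptyset\}$. Steps 3 and 4 give $\IP[n_t(a)=1]=|\bar\nu|\,\J(h_0)+o(1)$. Now let $\A'$ and $\RR'$ be the events $\A_{K-1}$ and $\RR_{K-1}$ for the threshold $ea$. The circle of level $K-1$ for that threshold is our circle $\partial\B_K$. It carries the same local time, and its $z$-value is $z_K+2$. Keeping our units of length, put
\[
 Y'=\frac{64}{\pi e^2}\int\one_{U(x)\cap\A'(x)\cap\RR'(x)}\,h_0\big(V\setminus\B_{K+g+1}(x)\big)\,dx .
\]
If the integrand is nonzero at $x$, then $x$ is within $e/8$ of the root of the whole set $V^e$. So $Y'\leq1$. By Step 2 for both thresholds and \eqref{isolated}, $Y'-\one\{n_t(a)=n_t(ea)=1\}\to0$ in probability.

We compute $\IE Y'$ as in Step 3. We have $\RR'\subset\{z_K\in I\}$, and \eqref{first} for the threshold $ea$ allows us to replace $\RR'$ by this event. We apply \eqref{markov} in the units of the threshold $ea$. For $z\in I$ and $\ell=(2K+z)^2/2$, Proposition~\ref{p_local}(ii) gives, uniformly,
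\[
 \IP_{K-1,\ell}[\A_{K-1}]=(1+o(1))\,|\bar\nu|\,\frac{z+2}{K-1}\,e^{-\ell/(K-1)}=(e^{-2}+o(1))\,|\bar\nu|\,\frac zK\,e^{-\ell/K}.
\]
Thus $\IE Y'=e^{-4}|\bar\nu|\,\J(h_0)+o(1)$, that is,
\[
 \IP[n_t(a)=n_t(ea)=1]=e^{-4}\,\IP[n_t(a)=1]+o(1).
\]
By \eqref{iid} and \eqref{oneclust}, $p(e)=e^{-4}$. So $\theta=4$, which proves (ii).

\medskip
\emph{Step 6: the number of clusters.} Proposition~\ref{p_local}(iii) gives $q>0$, and \eqref{selfsim} gives $\nu[\inr(\Gamma)>\lambda]=q\lambda^{-4}$ for $\lambda\geq1$. By \eqref{iid}, tightness and \eqref{DRZ},
\[
 \IE(1-q\lambda^{-4})^{n_t(a)}=\IP\big[\inr(\T\setminus W[0,t])\leq\lambda a\eps_t\big]+o(1)\to\IE\exp\big(-Z(\lambda a)^{-4}\big).
\]
So every subsequential limit $n$ of $n_t(a)$ satisfies $\IE(1-s)^n=\IE\exp(-sq^{-1}Za^{-4})$ for $0<s\leq q$. This identifies its law as the mixed Poisson law in the statement. Together with \eqref{iid}, this proves~(i).
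\end{proof}

\begin{proof}[Proof of Corollary~\ref{c_size}]
We may assume that $\sigma\leq\diam$. By Theorem~\ref{t_main}, $\nu$-a.e.\ cluster has finitely many components. Let $H$ be one of largest size, with ties broken at random. If $\sigma(H)>\lambda\geq1$, then $H$ is a component of $\Gamma^\lambda$. So \eqref{selfsim} gives
\[
 \nu\big[\sigma(H)>\lambda,\ H/\sigma(H)\in\cdot\,\big]=\lambda^{-4}\,\nu\big[\sigma(H)>1,\ H/\sigma(H)\in\cdot\,\big].
\]
It also gives $\nu[\sigma(H)>1]\geq\lambda^{-4}\nu[\sigma(H)>1/\lambda]$, which is positive for large $\lambda$. Put $c_\sigma=\nu[\sigma(H)>1]/q$, and let $H_\sigma$ have the law of $H/\sigma(H)$ given $\sigma(H)>1$.

From each $a$-cluster that contains a hole of size greater than $a\eps_t$, record the largest size, divided by $\eps_t$, and the corresponding normalized shape. By Theorem~\ref{t_main}(i), these records converge in total variation. Given $Z$, the limiting sizes form a Poisson process on $(a,\infty)$ with intensity $4c_\sigma Zu^{-5}du$, and the shapes are independent copies of $H_\sigma$. Take the largest point and let $a\to0$; since $Z>0$, the probability that there is no point tends to $0$.
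\end{proof}

\begin{proof}[Proof of Theorem~\ref{t_BRI}]
Let $\M_n=r_0^{-2}e^{2n}\,\IP_{n,2n^2}$. We first show that, on the event $D$ and for the trace in any fixed disk $\B_k$, the measures $\M_n$ converge to $\M$ in total variation.

Fix $j\leq-1$. Then $\M_n[\B_j\text{ is unvisited}]=r_0^{-2}e^{2n-2n^2/(n-j)}\to r_j^{-2}$. Given this event, the number of excursions hitting $\B_k$ is Poisson with mean
\[
 2n^2\Big(\frac1{n-k}-\frac1{n-j}\Big)\to2(k-j).
\]
They enter $\B_k$ at independent uniform points, and continue as Brownian motions conditioned to reach $\partial\B_n$ before $\B_j$. Such a path is a Brownian motion conditioned to avoid $\B_j$, stopped on $\partial\B_n$. By transience, the stopping affects the trace in $\B_k$ with probability tending to $0$. In the limit we obtain the description of $\BRI(1;r_j)$ in $\B_k$ given in \cite[Section~2]{CP20}.

It remains to control the event that $\B_j$ is visited. An excursion outside $S_0$ that hits $\B_j$ has to hit $\partial\B(1/4)$, then reach $\B_j$, and then reach $\partial\B_n$, without ever realizing $S_0$. By the argument for \eqref{nS}, these three requirements contribute factors $O(1/n)$, $O(1/|j|)$ and $O(1/n)$. Independently, there is no excursion in $S_0$ with probability at most $e^{-2n}$. So $\M_n[D,\ \B_j\text{ is visited}]\leq C/|j|$. Letting $j\to-\infty$ gives the claimed convergence, and also $\M[D]<\infty$.

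Given $\rho$, let $K$ be an integer with $\OO_K\subset\B(\rho)\subset\OO_{K+1}$. We have $\A(\rho)\subset\A_K$, and $V\cap\B(\rho)=V\cap\OO_K$ on $\RR_K$. For $n\geq2K$, Lemma~\ref{l_reg} applies to $\IP_{n,2n^2}$ with $\Lambda=e^{-2n}$. Together with \eqref{markov} and Proposition~\ref{p_local}(ii), it shows that
\[
 \big\|\M_n[\A(\rho),\ V\cap\B(\rho)\in\cdot\,]-w\bar\nu\big\|_{\rm TV}\leq o(w)+CK^{-11/10}
\]
as $K\to\infty$, uniformly in $n\geq2K$. Here
\[
 w=\M_n\Big[\frac{z_K}K\,e^{-\ell_K/K};\ K^{1/5}\leq z_K\leq K^{2/3}\Big].
\]
Apply \eqref{girs} between the levels $K$ and $n$, restricted to the paths with $\sqrt K\leq z_K\leq2\sqrt K$ and $R_u\geq u$ on $[K,n]$. This gives $w\geq cK^{-1/2}$. Letting $n\to\infty$ and then $\rho\to\infty$ proves (i).

For (ii), we use a restriction argument in the style of~\cite{Wer08}. It is proved there that a conformal map between two planar domains carries the restriction of $\mu$ to the loops in the first domain onto its restriction to the loops in the second. Also, the loops surrounding $0$ with outer radius in $[1,e]$ have finite positive mass. By scale invariance, the measure
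\[
 \one\{\overline{\B(1)}\subset G\}\,\lcap(G)^{-2}\,\mu(dG)
\]
is therefore finite and nonzero. Let $\mu_1$ be its normalization.

Let $A\supset\overline{\B(1)}$ be a continuum with connected complement. The conformal map from $\C\setminus A$ onto $\C\setminus\overline{\B(1)}$ that fixes infinity divides the capacity of every loop surrounding $A$ by $\lcap(A)$. Hence $\mu_1[A\subset G]=\lcap(A)^{-2}$. By \eqref{vacant}, this is also the probability that $A$ is contained in the component of the origin in the complement of $\BRI(1;1)$. That component is simply connected, since every trajectory is connected and unbounded. The events $\{A\subset G\}$ form a generating $\pi$-system on the simply connected domains containing $\overline{\B(1)}$. So the component has law $\mu_1$. By scaling, the component of the origin lies $\M$-a.e.\ outside any set as in (ii).

Letting $b\downarrow0$ in \eqref{vacant} shows that a compact set $A$ is unvisited with $\M$-measure $\lcap(A)^{-2}$. These numbers determine the finite restriction of $\M$ to the event that a given closed disk is unvisited, and countably many such events carry $\M$. Hence $\M$ is translation invariant. The conclusion thus extends to the components of all rational points, that is, to all components. By (i), the conditional probability that $V\cap\B(\rho)$ reaches $\partial\B(\rho)$ tends to $0$, and the property passes to $\nu$. Each $H_\sigma$ is a rescaled component of a cluster whose law is absolutely continuous with respect to $\nu$. This completes the proof.
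\end{proof}

\end{document}
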